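\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,theorem,geometry,enumerate}

\newcommand\qed{\hfill$\square$}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Def}[The]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand\bA{\mathbb{A}}
\newcommand\bI{\mathbb{I}}
\newcommand\bB{\mathbb{B}}
\newcommand\bD{\mathbb{D}}
\newcommand\cN{\mathcal{N}}
\newcommand\cM{\mathcal{M}}
\newcommand\cH{\mathcal{H}}
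\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cX{\mathcal{X}}
\newcommand\cP{\mathcal{P}}
\newcommand\Ql{\mathbb{Q}_\ell}
\newcommand\Zl{\mathbb{Z}_\ell}
\newcommand\eps{\varepsilon}
\newcommand\Fl{\mathrm{Fl}}

\begin{document}
\title{Special cycles on moduli of $p$-adic shtukas and higher derivatives of representation densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct classes of special cycles and a degree map on the moduli space of unitary $p$-adic shtukas of rank $n$ with $r$ legs. We calculate the intersection multiplicity of $n$ special cycles and prove that it equals the $r$-th central derivative of a representation density of hermitian forms. The result holds for all $n$, $r$ and $p$. It extends the Kudla--Rapoport formula from the first derivative to derivatives of every order.
\end{abstract}

\section*{Introduction}

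Let $F$ be a finite extension of $\mathbb{Q}_p$ with ring of integers $O$, uniformizer $\pi$ and residue field $\mathbb{F}_q$. The prime $p=2$ is allowed. Let $k$ be an algebraic closure of $\mathbb{F}_q$. We write $W(\cdot)$ for the $O$-Witt vectors and $\varphi$ for their Frobenius. Let $F'/F$ be the unramified quadratic extension, with ring of integers $O'\subset W(k)$, and let $V$ be a nondegenerate hermitian space over $F'$ of dimension $n$. Let $L\subset V$ be a lattice with Gram matrix $T$, and let $d$ be the valuation of $\det T$. The representation densities
\[
\alpha(1_m,T)=\lim_{t\to\infty}q^{-tn(2m-n)}\,\big|\{x\in M_{m,n}(O'/\pi^t);\ \bar x^{\,t}x= T\}\big|
\]
determine a polynomial $\Den(X,L)=\sum_jc_jX^j$ by the rule
\[
\Den((-q)^{-i},L)=\alpha(1_{n+i},T)/\alpha(1_{n+i},1_n)\qquad(i\ge0).
\]
It is zero if $T$ is not integral. The function $q^{ds}\Den(q^{-2s},L)$ is, up to normalization, the local factor of the $T$-th Fourier coefficient of a Siegel Eisenstein series. It has a functional equation with center $s=0$.

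Kudla and Rapoport discovered that first derivatives of representation densities are intersection multiplicities of special cycles on moduli spaces of $p$-divisible groups (\cite{KR1}, \cite{KR2}, \cite{KR3}). Terstiege confirmed their conjecture for certain degenerate intersections of Hirzebruch--Zagier cycles by reducing to the Drinfeld upper half plane (\cite{T1}). He then treated general Hirzebruch--Zagier cycles and the unitary case $n=3$ (\cite{T2}, \cite{T3}). Li and Zhang proved the conjecture in every dimension (\cite{LZ1}, \cite{LZ2}). For recent work on other fields and levels see \cite{Li}, \cite{HZ}, \cite{CHLZ}.

All these results concern the first derivative. Over function fields much more is true. Following \cite{YZ}, Feng, Yun and Zhang expressed the $r$-th derivative of a nonsingular Fourier coefficient by special cycles on moduli of shtukas with $r$ legs (\cite{FYZ}). They remark that for $r>1$ no analogue is known over number fields. Over a $p$-adic field, shtukas with several legs do exist (\cite{SW}). However, their moduli spaces lie over products such as $\Spd\mathbb{Z}_p\times\Spd\mathbb{Z}_p$ and are not formal schemes, so that the usual definition of intersection multiplicities does not apply. Our purpose is to define these multiplicities and to prove the formula for all $r$.

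For an affinoid perfectoid space $S=\Spa(R,R^+)$ over $k$ put
\[
\bA(S)=W(R^\circ),\qquad \bI(S)=\bigcup\nolimits_{\varpi}[\varpi]\,\bA(S),
\]
where $\varpi$ runs through the pseudo-uniformizers of $R$. These are v-sheaves. By a \emph{module} we mean a v-locally free $\bA$-module of finite rank. From now on a bar denotes reduction modulo $\bI$. An \emph{isogeny of degree $N$} is a map between modules of the same rank whose determinant is locally congruent modulo $\bI$ to a unit times $\pi^N$. For $N=1$ the determinant defines an untilt of $S$, called the \emph{leg} of the isogeny. We put $\sigma E=\varphi^*E^\vee$ and $\mathbf V=V\otimes_{O'}\bar{\bA}$. The hermitian form identifies $\sigma\mathbf V$ with $\mathbf V$.

Let $r\ge1$ and $\eps\in\{\pm1\}^r$. Let $\cN=\cN^\eps$ be the v-sheaf which classifies the following data.
\begin{enumerate}[(1)]
\item Modules $E_0,\dots,E_r$ of rank $n$ with $E_r=\sigma E_0$, and for $1\le i\le r$ an isogeny of degree one
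\[
g_i:E_{i-1}\to E_i\ \text{ if }\eps_i=1,\qquad g_i:E_i\to E_{i-1}\ \text{ if }\eps_i=-1 .
\]
\item Isomorphisms (\emph{framings}) $\varrho_i:\bar E_i[1/\pi]\to\mathbf V$ which are compatible with the $g_i$ and satisfy $\varrho_r=\sigma\varrho_0$.
\end{enumerate}
This is the moduli problem of a unitary Rapoport--Zink space, written in terms of Breuil--Kisin--Fargues modules and with $r$ modifications in place of one. The legs define a map $\cN\to(\Spd W(k))^r$. They move independently, since each $g_i$ may be altered by any matrix with entries in $\bI$.

For $x\in V$ the \emph{special cycle} $Z(x)\subset\cN$ is the locus where $x$ and the linear form $(\cdot,x)$ lift to elements $\alpha_i\in E_i$ and $\beta_i\in E_i^\vee$ which are compatible with the $g_i$ and satisfy $\alpha_r=\varphi^*\beta_0$, $\beta_r=\varphi^*\alpha_0$. Let $\ell\ne p$ be a prime and $\Lambda$ a finite quotient of $\Zl$. By a perfect projective scheme we mean the perfection of a projective $k$-scheme.

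\begin{The}\label{A}
\begin{enumerate}[(i)]
\item The equations of $Z(x)$ define a canonical class $[Z(x)]\in H^{2r}_{Z(x)}(\cN,\Lambda(r))$. If $x_1,\dots,x_n$ is a basis of $L$, then $Z(L)=\bigcap_i Z(x_i)$ is a perfect projective scheme, and the product $[Z(x_1)]\cdots[Z(x_n)]$ depends only on $L$.
\item For every perfect projective scheme $Z$ which is locally closed in $\cN$ there are canonical isomorphisms
\[
H_i(Z,\Lambda)\cong H^{2rn-i}_Z(\cN,\Lambda(rn)),
\]
compatible with enlarging $Z$.
\end{enumerate}
\end{The}

The case $i=0$ of (ii) gives a degree map. Passing to the limit over $\Lambda$, we define
\[
\Int^\eps(L)=\deg\big([Z(x_1)]\cdots[Z(x_n)]\big)\in\Zl .
\]
In general the intersection is degenerate, that is, $Z(L)$ has positive dimension.

\begin{The}\label{B}
If $d\not\equiv r\bmod2$, then $\Int^\eps(L)=0$. Otherwise, with $c_{-1}=0$,
\[
\Int^\eps(L)=\sum_{0\le j\le d/2}(c_j+c_{j-1})\prod_{s=1}^r\frac{d-2j+1+\eps_s\big(\sum_{t<s}\eps_t-\sum_{t>s}\eps_t\big)}2 .
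\]
In particular $\Int^\eps(L)$ is an integer which does not depend on $\ell$.
\end{The}

The sign $\eps_i$ records one of the two embeddings of $O'$ at the $i$-th leg. Thus the full moduli space with $r$ legs is the disjoint union of the $\cN^\eps$. Our main result is the following.

\begin{The}\label{C}
For every lattice $L\subset V$ and every $r\ge1$,
\[
\sum_{\eps\in\{\pm1\}^r}\Int^\eps(L)=\frac1{(\log q)^r}\Big(\frac{\partial}{\partial s}\Big)^r\Big|_{s=0}\Big(q^{ds}\Den(q^{-2s},L)\Big).
\]
\end{The}

For $r=1$ and odd $d$ the two theorems give $\Int^{\pm1}(L)=-\frac{\partial}{\partial X}\Den(X,L)|_{X=1}$. For odd $p$ this is the classical intersection multiplicity of Kudla--Rapoport divisors, by the main theorem of \cite{LZ1}. We do not use that theorem. We compare the two intersection theories only through these values. Our results are local, and we do not treat ramified extensions or orthogonal groups.

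Theorem \ref{A} rests on the fact that Frobenius is a contraction on $\bI$. The equations of $Z(x)$, and those of the diagonal of $\cN$, are therefore small perturbations of linear equations with finite-dimensional cokernel. We attach Thom classes to such equations, in analogy with the Leray--Schauder degree. That a formal neighborhood in a space of shtukas is a quotient of a space of matrices by a twisted action was used by Gleason (\cite{Gl}).

For the other two theorems we write $\Int^\eps(L)$ as a trace on the cohomology of the scheme of lattices between $L$ and $L^\vee$. The idea of changing the order of the intersections, so that a space of Hitchin type appears, is taken from \cite{YZ} and \cite{FYZ}. The localization at a contracting fixed point is modelled on \cite{Fu} and \cite{V}. In place of the perverse sheaves of \cite{FYZ} we evaluate the trace by an action of $GL_2$. In equal characteristic such actions go back to Ginzburg (\cite{Gi}), and the cohomology rings in question are described in \cite{BO}. The substitution $q\mapsto-q$ which produces the density appears for Springer fibres in \cite{HS} and \cite{FYZ}.

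Section 1 constructs the Thom classes, and section 2 proves Theorem \ref{A}. Section 3 determines the cohomology of the scheme of intermediate lattices. The trace formula is proved in section 4. In section 5 we compare with representation densities and obtain Theorems \ref{B} and \ref{C}.

%---------------------------------------------------------------
\section{Isogenies, contractions and Thom classes}

All sheaves are small v-sheaves over $k$. Products are taken over $\Spd k$, and ``locally'' refers to the v-topology. Cohomology has coefficients in $\Lambda$ unless others are given, and we omit Tate twists. We use the six operations of \cite{S}, and in particular the following facts.
\begin{enumerate}[(S1)]
\item For a qcqs map $f$, the functor $Rf_*$ on $D^+_{\text{\'et}}$ commutes with every base change (\cite{S}, Proposition 17.6).
\item If $C/k$ is an algebraically closed nonarchimedean field, then $Y$ and $Y\times\Spa C$ have the same cohomology (\cite{S}, Theorem 19.5).
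\item Discs and projective spaces over an untilt are cohomologically smooth and have the usual cohomology and trace maps (\cite{S}, \S\S23, 24).
\end{enumerate}
A perfect projective scheme $Z$ is identified with the sheaf associated to $S\mapsto Z(R^\circ)$, or equivalently to $S\mapsto Z(R)$. This does not change its cohomology (\cite{S}, \S27).

Cohomology with supports in a locally closed subsheaf is computed in an open subsheaf in which it is closed. For closed subsheaves $Z_2\subset Z_1\subset Y$, composition in the derived category gives a product
\[
H^a_{Z_1}(Y)\times H^b_{Z_2}(Z_1)\to H^{a+b}_{Z_2}(Y).
\]

Let $\bB:S\mapsto R^+$ be the closed unit ball. For $\cF\in D^+_{\text{\'et}}(Y)$ we have $R\Gamma(Y\times\bB,\cF)=R\Gamma(Y,\cF)$. So a class on $Y\times\bB$ with supports in $Z\times\bB$ has the same restriction to $c=0$ and to $c=1$. We refer to this as \emph{homotopy}.

\begin{Def}\emph{A map $P\to Y$ is \emph{convex} if it is surjective and there is a map $\bB\times P\times_YP\to P$ over $Y$ which restricts to the two projections at $c=0$ and $c=1$.}
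\end{Def}

For example, torsors under $\bI E$ or under $1+\bI\End(E)$ are convex. One joins $0$ to $v$ by $[c]v$.

\begin{Lem}\label{convex}
If $P\to Y$ is convex and $\cF\in D^+_{\text{\rm\'et}}(Y)$, then $R\Gamma(Y,\cF)=R\Gamma(P,\cF)$. The same holds with supports in a closed subsheaf of $Y$ and its preimage.
\end{Lem}
\emph{Proof.} Convexity is stable under base change. By descent we may assume that there is a section. The identity of $P$ is then homotopic over $Y$ to the retraction onto this section. \qed

\medskip
At a geometric point we put $\|\sum[a_i]\pi^i\|=\sup|a_i|$, using the absolute value of rank one. This defines a complete ultrametric norm on the fibre of any module. Inequalities between norms are meant at every geometric point. For $\varpi\in R^\circ\cap R^\times$, a section $a$ of a module $A$ lies in $[\varpi]A$ if and only if $\|a\|\le|\varpi|$.

\begin{Lem}\label{isog}
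Let $\iota:A\to B$ be an isogeny of degree $N$ with cokernel $K$.
\begin{enumerate}[(i)]
\item Locally, $\iota$ is an isomorphism followed by $N$ maps of free modules with cokernels $\bA/\xi_i$. Here $\xi_i=\pi-[a_i]$ with $a_i$ topologically nilpotent. The map $\iota$ is an isometry.
\item Suppose that such a factorization exists over the affinoid $S$. Let $b\in B(S)$ and $\varpi\in R^\circ\cap R^\times$. Then the condition $\dist(b,\iota A)\le|\varpi|$ is closed on $S$, and the condition $\dist(b,\iota A)<|\varpi|$ is open. If the latter holds everywhere, then $b\in\iota A(S)+[\varpi]B(S)$.
\end{enumerate}
\end{Lem}
\emph{Proof.} \emph{i}) At a geometric point, $\det\iota$ is a unit times a product $\xi_1\cdots\xi_N$ (\cite{FF}, \S2.4). Over the valuation ring $\bA/\xi_1$ the matrix $\iota$ is singular, so its image is killed by a surjective linear form. Hence $\iota$ factors through a free submodule $B_1$ with $B/B_1=\bA/\xi_1$, and we continue with $B_1$.

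If $\det\iota$ is a unit times $\pi^N$ modulo $[\varpi]$, then $|a_i|^N\le|\varpi|$. This bound is uniform. So the factorizations can be combined over a product of points, where $R^\circ$ is a product of valuation rings, and such spaces cover the base. The ring $\bA/\xi_i$ consists of the power-bounded functions on an untilt. Thus $K$ has no $[\varpi]$-torsion, and $\iota$ is an isometry.

\emph{ii}) Let $\kappa\in K$ be the image of $b$. Write $0\to K'\to K\to\bA/\xi_1\to0$, and let $\kappa''$ be the image of $\kappa$ in $\bA/\xi_1$. Each of the two conditions implies the same condition for the function $\kappa''$, and this is closed, respectively open. On an affinoid where it holds, we subtract from $\kappa$ an element of $[\varpi]K$, respectively $[\varpi]\bI K$, and arrange that $\kappa\in K'$. The quotient norm of $K$ restricts to that of $K'$, because $\bA/\xi_1$ has no $[\varpi]$-torsion. All assertions follow by induction on $N$. The induction also shows that the distance is unchanged by extensions of the field. \qed

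\medskip
Put $K_\eta=K[1/[\varpi]]$. By the lemma, $K_\eta$ is locally an iterated extension of $N$ affine lines over untilts. The extensions split as torsors over affinoids, so $K_\eta$ is locally on the base cohomologically smooth. The origin of an affine line has a cycle class, the boundary of the Kummer class of a coordinate. The product of these $N$ classes is a \emph{Thom class} in $H^{2N}_0(K_\eta)$. By smooth base change, multiplication by it identifies the cohomology of the base with the cohomology of $K_\eta$ with supports in $0$, for any coefficients from the base.

This class does not depend on the factorization, and hence exists globally. Indeed, it suffices to compare two composition series of $K_\eta$ at a geometric point. By the Jordan--H\"older argument we may assume that they differ in one term. The subquotient of length two in question is then a direct sum, and the two classes differ by the order of two factors of even degree.

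The subsheaf $\bI K\subset K_\eta$ is open by Lemma \ref{isog}, and $\bI B\to\bI K$ is convex. By pullback we obtain a Thom class $\theta_\iota\in H^{2N}_{\iota(\bI A)}(\bI B)$.

\begin{Def}\emph{Let $A$, $B$ be modules on a sheaf $Y$. A map of sheaves $\delta:\bI A\to\bI B$ over $Y$ is a \emph{contraction} if for every affinoid $S\to Y$ with a pseudo-uniformizer $\varpi_0$ there is a pseudo-uniformizer $\lambda$ on $S$ such that
\[
\|\delta(a)-\delta(a')\|\le|\lambda|\,\|a-a'\|\qquad\text{for }a,a'\in[\varpi_0]A .
\]
A map $f=\iota+\delta$ with $\iota$ linear and $\delta$ a contraction is \emph{admissible}. It is a \emph{system of degree $N$} if $\iota$ is an isogeny of degree $N$.}
\end{Def}

The linear part $\iota$ is unique modulo $\bI$. Constants, $\varphi$-linear maps, bilinear maps and linear maps with entries in $\bI$ are contractions. The map $v\mapsto(1+v)^{-1}-1$ is admissible, and so are sums and composites of admissible maps. A system is an isometry. A system of degree $0$ is bijective, and its inverse is again a system.

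\begin{Pro}\label{thom}
A system $f$ of degree $N$ is a closed immersion. There is a unique way to attach classes $\theta_f\in H^{2N}_{\im f}(\bI B)$ to all systems which is compatible with base change and gives $\theta_\iota$ for linear systems. For $\cF\in D^+_{\text{\rm\'et}}(Y)$, multiplication by $\theta_f$ is an isomorphism
\[
R\Gamma(Y,\cF)\to R\Gamma_{\im f}(\bI B,\cF)[2N].
\]
\end{Pro}
\emph{Proof.} We first work over an affinoid $S$ as in Lemma \ref{isog} (ii). Choose $\varpi_0$ such that $f(0)$ lies in $B_0=[\varpi_0]B$. Put $A_0=[\varpi_0]A$ and choose $\lambda$ as in the definition. Then $f(A_0)=B_0\cap\im f$. Let
\[
P=\{y\in B_0;\ \dist(y,\iota A)>|\lambda|\,\|y\|\}.
\]
This subsheaf does not involve $\delta$.

{\bf Claim:} \emph{$f(A_0)$ is closed in $B_0$, and $(y,a)\mapsto y+f(a)$ is a convex map from $P\times_S A_0$ onto its complement.}

If $y=f(a')-f(a)$, then $\|a'-a\|=\|y\|$, and hence $\dist(y,\iota A)\le|\lambda|\|y\|$. So the image of our map does not meet $f(A_0)$.

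Let $b$ be a section of $B_0$ over an affinoid, and let $s$ be a geometric point. Suppose that near $s$ we have found $a$ with $\|b-f(a)\|\le|\varpi|$. We start with $a=0$ and $\varpi=\varpi_0$. If $\dist(b-f(a),\iota A)>|\lambda\varpi|$ at $s$, then by Lemma \ref{isog} this holds near $s$, and there $b-f(a)\in P$. Otherwise the lemma gives, on a smaller neighborhood, an element $a'\in[\varpi]A$ with
\[
\|b-f(a)-\iota a'\|\le|\lambda^{1/p}\varpi|,
\]
and we replace $(a,\varpi)$ by $(a+a',\lambda^{1/p}\varpi)$. If the procedure does not stop, it converges at $s$ to a preimage of $b$. Hence the points at which $b$ has no preimage form an open set, over which $b$ lifts locally to $P\times_S A_0$. If this set is empty, the procedure runs on the whole affinoid and shows that $b\in f(A_0)$.

Finally, suppose that $y=b-f(a)$ and $y'=b-f(a')$ lie in $P$. Put $a_c=a+[c](a'-a)$ and $y_c=b-f(a_c)$. Consider a point at which, say, $\|y'\|\le\|y\|$. Both $\|a_c-a\|$ and $\|a_c-a'\|$ are at most $\|a'-a\|\le\|y\|$. So $\|y_c\|\le\|y\|$, and $y_c-y$ lies within $|\lambda|\|y\|$ of $\iota A$. Therefore $y_c$ has the same distance from $\iota A$ as $y$, and $y_c\in P$. This proves the claim.

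By Lemma \ref{convex}, the complex $R\Gamma_{\im f}(B_0,\cF)$ is the fibre of $R\Gamma(S,\cF)\to R\Gamma(P,\cF)$, also after any base change. So it is the same as for the linear system $\iota$. In the linear case it equals $R\Gamma(S,\cF)[-2N]$ by excision, because $[\varpi_0]K$ contains an open neighborhood of $0$ in $K_\eta$.

We apply this to the family $f_c=\iota+[c]\delta$ over $S\times\bB$. The relative cohomology with supports of this family is a constant sheaf of rank one in degree $2N$. If we enlarge $B_0$, the restriction map between these constant sheaves is an isomorphism at $c=0$, and hence everywhere. Since $\bI B$ is an increasing union of such $B_0$, the same description holds for $\bI B$.

Over a general $Y$, the relative cohomology of $\bI B$ with supports in $\im f_c$ is therefore a local system of rank one on $Y\times\bB$, placed in degree $2N$, which comes from $Y$. The class $\theta_\iota$ at $c=0$ extends uniquely to a trivialization. We must define $\theta_f$ as its value at $c=1$. If $\iota'$ is another linear part of $f$, the same construction with $\iota+[c'](\iota'-\iota)$ shows by homotopy that $\theta_f$ does not depend on the choice. \qed

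\medskip
We regard a system $f$ as the equation $f(v)=0$ in the unknown $v$. It has at most one solution, and the locus $Z(f)\subset Y$ where a solution exists is closed. Pulling back $\theta_f$ along the zero section, we obtain
\[
[f]\in H^{2N}_{Z(f)}(Y).
\]
For $b\in\bI B(Y)$ we have $[f-b]=b^*\theta_f$, by the homotopy $f-[c]b$. In particular the class of a linear equation $\iota v=b$ is the pullback of the Thom class of $K_\eta$ along $b$.

\begin{Lem}\label{rules}
\begin{enumerate}[(i)]
\item If $\psi$ is a system of degree $0$, then $[f\circ\psi]=[f]$.
\item Let $\Psi(v,b)$ be admissible, with $\Psi(v,0)=0$ and with invertible linear part in $b$. Then $[\Psi(v,f(v))]=[f]$.
\item Let $f(v_1,v_2)=(f_1(v_1),f_2(v_1,v_2))$ be admissible, where $f_i$ is a system in $v_i$. Then $[f]=[f_1]\cdot[f_2]$. Here $f_2$ is regarded as a system over $Z(f_1)$, with the solution of $f_1=0$ inserted for $v_1$.
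\end{enumerate}
\end{Lem}
\emph{Proof.} In (i) and (ii) multiply the nonlinear part of $\psi$, respectively $\Psi$, by $[c]$. The solution locus does not depend on $c$. By homotopy we are reduced to isomorphisms of modules, with which the construction is compatible.

For (iii) it suffices to treat the system $f-b$ over the base $\bI B$. By Proposition \ref{thom} the product is then a multiple of $\theta_f$ by an element of $H^0(Y,\Lambda)$, whose formation commutes with base change. By homotopy we may assume that $f$ is the direct sum of two linear systems. Then the factor is $1$ by definition. \qed

\medskip
We will also allow the unknown to range over a torsor under $\bI A$. By Lemma \ref{convex} and part (i), the class is defined independently of the choice of an origin. Part (ii) allows us to substitute one equation of a system into another, and to apply an invertible transformation to both sides of an equation.

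%---------------------------------------------------------------
\section{Special cycles}

For a module $E$ let $P_m(E)$ be the module of \emph{pairs} $y=(\alpha,\beta)$, where $\alpha:\bA^m\to E$ and $\beta:E\to\bA^m$. An isomorphism $h$ acts by $hy=(h\alpha,\beta h^{-1})$. In terms of matrices we put
\[
\sigma h=\varphi(h^{-1})^t,\qquad\sigma y=(\varphi(\beta)^t,\varphi(\alpha)^t)\in P_m(\sigma E),
\]
so that $\sigma(hy)=\sigma h\cdot\sigma y$. Let $g=(g_i)$ be a chain of isogenies of type $\eps$, and let $y_i\in P_m(E_i)$. We write $\partial_g(y_0,\dots,y_r)$ for the tuple whose $i$-th component is
\[
\begin{cases}(g_i\alpha_{i-1}-\alpha_i,\ \beta_{i-1}-\beta_ig_i)&\text{if }\eps_i=1,\\
(\alpha_{i-1}-g_i\alpha_i,\ \beta_{i-1}g_i-\beta_i)&\text{if }\eps_i=-1.\end{cases}
\]
As a function of $y_{i-1}$, this component has as linear part an isogeny of degree $m$.

Vectors $x_1,\dots,x_m\in V$ and the linear forms $(\cdot,x_i)$ define a pair $\mathbf x$ for $\mathbf V$. Since the form is hermitian, $\sigma\mathbf x=\mathbf x$. Let $U\subset\cN$ be the locus where $\mathbf x$ lies in $\overline{P_m(E_i)}$ for all $i$. This condition says locally that finitely many Teichm\"uller coordinates are topologically nilpotent, so $U$ is open. On $U$ we consider the equation
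\begin{equation}\label{cyc}
\partial_g(y_0,\dots,y_{r-1},\sigma y_0)=0,
\end{equation}
where the unknown $y_i$ ranges over the lifts of $\mathbf x$ to $P_m(E_i)$. The term $\sigma y_0$ is a contraction. So the linear part is triangular, and (\ref{cyc}) is a system of degree $rm$. Its solution locus is $Z(x_1)\cap\dots\cap Z(x_m)$.

\begin{Def}\emph{The class $[Z(x)]\in H^{2r}_{Z(x)}(\cN)$ is the class of the system (\ref{cyc}) for $m=1$.}
\end{Def}

From now on $x_1,\dots,x_n$ is a basis of $L$ and $\mathbf x=(\alpha,\beta)$ is the associated pair, so that $\beta\alpha=T$. If $T$ is not integral, then $U$ is empty. We therefore assume that $L\subset L^\vee$. Let $M_j$ be the scheme of lattices
\[
L\otimes_{O'}W\subset E\subset L^\vee\otimes_{O'}W
\]
for which the first inclusion has degree $j$. It is closed in the Witt vector Grassmannian and is a perfect projective scheme (\cite{Z}, \cite{BS}). The union $M=\coprod_{j=0}^dM_j$ classifies the modules of rank $n$ with a pair $(\alpha,\beta)$ such that $\beta\alpha=T$. Thus $\sigma$ acts on $M$, and it maps $M_j$ isomorphically onto $M_{d-j}$.

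\medskip\noindent
\emph{Proof of Theorem \ref{A} (i).} By Lemma \ref{rules} (iii), the product of the $[Z(x_i)]$ is the class $[Z(L)]$ of (\ref{cyc}) for $m=n$. A change of basis of $L$ acts linearly on the unknowns and on the equations, so it does not change this class.

For a solution of (\ref{cyc}), the matrix $T'=\beta_i\alpha_i$ does not depend on $i$ and satisfies $T'=\varphi(T')^t$. Hence $\|T'-T\|=\|T'-T\|^q<1$, and so $T'=T$. It follows that $Z(L)$ is the closed subscheme of $M^{r+1}$ of chains of type $\eps$ with $E_r=\sigma E_0$. \qed

\begin{Def}\emph{Let $\cX$ be a sheaf with locally closed diagonal. A \emph{diagonal class of dimension $N$} is a symmetric class $\Delta_\cX$ of degree $2N$ on $\cX\times\cX$, supported on the diagonal, with the following property. For every map $Y\to\cX$ with graph $\Gamma$ and every $\cF\in D^+_{\text{\'et}}(Y)$, multiplication by the pullback of $\Delta_\cX$ is an isomorphism
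\[
R\Gamma(Y,\cF)\to R\Gamma_\Gamma(Y\times\cX,\cF)[2N].
\]}
\end{Def}

The property is local on $Y$. The exterior product of two diagonal classes is a diagonal class.

\begin{Pro}\label{diagonal}
The sheaf $\cN$ has a canonical diagonal class of dimension $rn$.
\end{Pro}
\emph{Proof.} Consider the open subsheaf of $\cN\times\cN$ on which the framings identify $\bar E'_i$ with $\bar E_i$ for all $i$. The choices of isomorphisms $E_i'\cong E_i$ for $i<r$ which lift these identifications form a convex cover. On this cover we have two chains $g'\equiv g\bmod\bI$ on the same modules. An isomorphism of the two points is a solution of
\begin{equation}\label{dia}
(h_0,\dots,h_{r-1},\sigma h_0)\cdot g'=g,\qquad h_i\in1+\bI\End(E_i).
\end{equation}
The term $\sigma h_0$ is a contraction. The linear part is triangular, and its diagonal blocks are, up to sign, left or right multiplications by the $g'_i$. So (\ref{dia}) is a system of degree $rn$. In particular the objects of $\cN$ have no automorphisms, and the diagonal is locally closed.

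The class of (\ref{dia}) descends to a class $\Delta_\cN$ by Lemma \ref{convex}. Applying $h^{-1}$ to both sides and using Lemma \ref{rules}, we see that it is symmetric. Now fix the first point over $Y$. Every chain congruent to $g'$ defines a point of $\cN$. So our cover is the whole sheaf $g'+\bI B$ of such chains, and the class is the Thom class of $h\mapsto h\cdot g'-g'$. The required property is Proposition \ref{thom}. \qed

\medskip
Theorem \ref{A} (ii) now follows from the next proposition. We write $\omega_Z$ for the dualizing complex of $Z$, so that $H_i(Z)=H^{-i}(Z,\omega_Z)$.

\begin{Pro}\label{duality}
Let $\cX$ have a diagonal class of dimension $N$, and let $Z\subset\cX$ be a locally closed perfect projective scheme. Then integration over $Z$ defines isomorphisms
\[
\cl:H_i(Z)\to H^{2N-i}_Z(\cX),\qquad\gamma\mapsto\int_Z\gamma\cdot\Delta_\cX|_{Z\times\cX}.
\]
They are $H^*(Z)$-linear and compatible with enlarging $Z$. If $H_*(Z)$ is free, then for every sheaf $Y$ they induce $H_*(Z)\otimes H^*(Y)\cong H^*_{Z\times Y}(\cX\times Y)$.
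\end{Pro}
\emph{Proof.} We may assume that $Z$ is closed. Let $\Gamma\subset Z\times\cX$ be the graph of the inclusion, and let $f:Z\times\cX\times Y\to\cX\times Y$ be the projection. The constant sheaf on $Z$ is universally locally acyclic over $k$, so the dualizing complex commutes with base change (\cite{FS}, Propositions IV.2.30 and IV.2.15). Thus $Rf^!\Lambda$ is the pullback of $\omega_Z$. The proper map $f$ sends $\Gamma\times Y$ isomorphically onto $Z\times Y$. By adjunction and the property of $\Delta_\cX$,
\[
R\Gamma_{Z\times Y}(\cX\times Y,\Lambda)=R\Gamma_{\Gamma\times Y}(Z\times\cX\times Y,\omega_Z)\cong R\Gamma(Z\times Y,\omega_Z)[-2N].
\]
For $Y=\Spd k$ this is $\cl$. The compatibilities follow from the projection formula, and the last assertion follows from (S1). \qed

\medskip
In particular $H^{2N}_Z(\cX)$ is generated by the \emph{point classes} $\cl(z)=\Delta_\cX|_{z\times\cX}$, where $z\in Z(k)$. The map $\deg$ is the homomorphism which sends each point class to $1$.

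%---------------------------------------------------------------
\section{Intermediate lattices and Hecke operators}

Let $E$ be a module of rank $n$ on a sheaf $Y$, and let $\cP(E)\to Y$ be the sheaf of isogenies $g:E'\to E$ of degree one. Such an isogeny is given by its leg $\xi$ and a line bundle quotient $\mathcal L$ of $E/\xi$. So $\cP(E)$ is a bundle of projective spaces of dimension $n-1$ over $Y\times\Spd W(k)$. We put $\tau=c_1(\mathcal L)$.

Let $\bD:S\mapsto R^{\circ\circ}$ be the open unit disc. It maps to $\Spd W(k)$ by $a\mapsto\pi-[a]$. Let $\Sigma\subset\cP(E)$ be closed, and suppose that on its pullback to $\bD$ we have, locally on $Y$, a bound $|a|\le|\varpi|$ with a pseudo-uniformizer $\varpi$. This pullback is then proper over $Y$. Pulling back to $\bD$ and applying the trace maps of the projective bundle and of the disc, we obtain
\[
\textstyle\int:H^{*+2n}_\Sigma(\cP(E))\to H^*(Y).
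\]
This map commutes with base change, is compatible with supports on $Y$, and satisfies the projection formula.

\begin{Lem}\label{point}
Let $Y=\Spd k$ and let $g'$ be a $k$-point of $\cP(E)$. The class on $\cP(E)$ of the equation $g'h^{-1}=g$ in the unknown $h$ has integral $1$.
\end{Lem}
\emph{Proof.} We may assume that $g'=\diag(1,\dots,1,\pi)$. After pullback to $\bD$, we can take for $g$ the identity matrix with its last row replaced by $(z_1,\dots,z_{n-1},\pi-[a])$. Here the $z_i$ lift affine coordinates on the projective space. The equation is linear in $h^{-1}-1$, and its class is the product of the Kummer classes of the entries of this row modulo $\pi$. This is the class of the point $a=z_1=\dots=z_{n-1}=0$. \qed

\medskip
Now let $\alpha:E^0\to E$ be an isogeny of degree $m\ge1$. It induces a section of the vector bundle $\Hom(E^0,\mathcal L)$ on $\cP(E)$. The zero locus $Y'$ of this section is the locus where $\alpha$ factors through $g$. Let $u\in H^{2n}_{Y'}(\cP(E))$ be the pullback of the Thom class. On $Y'$ the leg divides $\det\alpha$, so we can define the $H^*(Y)$-linear \emph{transfer}
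\[
\textstyle\tr:H^*(Y')\to H^*(Y),\qquad h\mapsto\int u\cdot h .
\]

\begin{Lem}\label{transfer}
We have $\tr(1)=m$. Suppose that $E^0=\bA^n$ and that $\alpha$ is a composite $E^0\to E^1\to\dots\to E^m=E$ of isogenies with legs $\xi_i=\pi-[a_i]$. Let $\tau_i$ be the Chern class of $E^i/E^{i-1}$. Then
\[
\tr(\tau^e)=\tau_1^e+\dots+\tau_m^e\qquad(e\ge0).
\]
\end{Lem}
\emph{Proof.} The first assertion is local and follows from the second. For the second we may take for $Y$ the sheaf of all such chains. It is an iterated projective bundle over $\bD^m$. Its cohomology therefore restricts isomorphically to any geometric fibre, and we choose a fibre on which the legs $\xi_i$ are distinct.

There $Y'$ is the disjoint union of $m$ sections, and $\tau$ restricts to $\tau_i$ on the $i$-th one. It remains to show that the part of $u$ along this section has integral $1$, which can be checked at a geometric point of $Y$. For $\xi$ near $\xi_i$ the other factors of $\alpha$ are invertible on the untilt. In suitable affine coordinates our section is therefore $(z_1,\dots,z_{n-1},\xi_i\bmod\xi)$. Integration over the projective space leaves the Kummer class of the function $\xi_i\bmod\xi$ on $\bD$. By homotopy its integral does not depend on $a_i$. For $a_i=0$ the function is $a^\sharp$, which has the same Kummer class as $a$. So the integral is $1$. \qed

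\medskip
For $Y=M_j$ and $E^0=L\otimes W$, the locus $Y'$ is the scheme $M_{j-1,j}$ of nested lattices. We define the \emph{Hecke operator}
\[
e_{+1}:H^*(M_{j-1})\to H^*(M_{j-1,j})\xrightarrow{\ \tr\ }H^*(M_j).
\]
The same construction with dual modules, and with $\beta^t$ in place of $\alpha$, gives $e_{-1}:H^*(M_{j+1})\to H^*(M_j)$. Both operators preserve the degree. They pass to $\Zl$- and $\Ql$-coefficients.

Let $\Fl$ be the scheme of complete flags $L\otimes W=E^0\subset\dots\subset E^d=L^\vee\otimes W$, with its Chern classes $\tau_1,\dots,\tau_d$. The maps from $\Fl$ to $M_j$ and to $M_{j-1,j}$ are composites of maps of the form $Y'\to Y$. Since $\tr(1)\ne0$, they are injective on cohomology with $\Ql$-coefficients. By Lemma \ref{transfer} and its dual, the power sums of $\tau_1,\dots,\tau_j$ and those of $\tau_{j+1},\dots,\tau_d$ come from $M_j$. We obtain a homomorphism
\[
\kappa_j:R_j:=\Ql[\tau_1,\dots,\tau_d]^{S_j\times S_{d-j}}\to H^*(M_j,\Ql).
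\]

The scheme $M$ depends only on the exponents $a_1,\dots,a_n$ of the elementary divisors of $L^\vee/L$. We put
\[
S_{a_1,\dots,a_n}(X,z)=\sum_{i,j}\dim H^{2i}(M_j,\Ql)\,X^jz^i .
\]

\begin{Pro}\label{cohom}
The cohomology $H^*(M_j,\Zl)$ is free and lies in even degrees, and $\kappa_j$ is surjective. If $a_n\ge1$ is maximal among the $a_i$, then
\begin{equation}\label{rec}
S_{a_1,\dots,a_n}(X,z)=X\,S_{a_1,\dots,a_{n-1},a_n-1}(X,z)+S_{a_1,\dots,a_{n-1}}(zX,z).
\end{equation}
\end{Pro}
(For numbers of subgroups this recursion is due to Stehling, \cite{St}.)

\medskip\noindent
\emph{Proof.} We use induction on $d$, the case $d=0$ being trivial. We prove more precisely that $H^*(M_j,\Ql)$ equals its subring $R$ of symmetric polynomials in $\tau_1,\dots,\tau_j$. Choose a basis $v_i$ of $E^0$ such that the $\pi^{-a_i}v_i$ form a basis of $E^d$.

Let $M'\subset M_j$ be the closed locus where $\pi^{-1}v_n\in E$. It is the scheme $M_{j-1}$ for the exponents $(a_1,\dots,a_{n-1},a_n-1)$. On its complement $M''$, the vector $v_n$ is nowhere zero in $E/\pi E$. So $E^\flat=E/Wv_n$ is a point of the scheme $M^\flat$ which is $M_j$ for the exponents $(a_1,\dots,a_{n-1})$. The lattice $E$ is the graph of a homomorphism
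\[
E^\flat/(E^0)^\flat\to W[1/\pi]v_n/Wv_n .
\]
Every such homomorphism occurs, because $a_n$ is maximal. Thus $M''$ is the restriction to $M^\flat$ of the group $K=(E^0)^\vee/E^\vee$. After pullback to flags, $K$ is an iterated extension of $j$ line bundles. Hence multiplication by the Thom class is an isomorphism $H^*(M^\flat)\to H^{*+2j}_c(M'')$. By induction the long exact sequence breaks up into
\[
0\to H^{*-2j}(M^\flat,\Zl)\to H^*(M_j,\Zl)\to H^*(M',\Zl)\to0 .
\]
This proves freeness, evenness and (\ref{rec}).

The group $K$ is defined on all of $M_j$. The last vector of the dual basis gives a section of it, which is the tautological section over $M''$ and whose zero locus is $M^\flat\subset M''$. Let $\theta\in H^{2j}(M_j,\Ql)$ be the pullback of the Thom class along this section. On $\Fl$ it becomes $\pm\tau_1\cdots\tau_j$, so $\theta\in R$. The power sums of positive degree restrict to the corresponding power sums on $M^\flat$, and also on $M'$, where the additional line is constant. By induction $R$ surjects onto the cohomology of $M^\flat$ and of $M'$. So the kernel of the restriction to $M'$ is $\theta R\subset R$, and $R$ is the whole ring. \qed

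\begin{Pro}\label{gl2}
Each $H^{2i}(M,\Ql)$ is a polynomial representation of $GL_2$ of degree $d$ in which $\diag(1,z)$ acts on $H^{2i}(M_j,\Ql)$ by $z^j$. The operators $e_{+1}$ and $e_{-1}$ are the actions of the elements $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ of the Lie algebra. The operator $\sigma^*$ is $(-q)^i$ times the action of the group element $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.
\end{Pro}
\emph{Proof.} Any $P\in R_{j-1}$ can be written as $\sum_e\tau_j^eP_e$ with $P_e\in R_j$. On $M_{j-1,j}$ we then have $\kappa_{j-1}(P)=\sum_e\tau^e\kappa_j(P_e)$, as one checks on $\Fl$. Lemma \ref{transfer} gives
\[
e_{+1}\kappa_{j-1}(P)=\kappa_j\Big(\sum_{w\in S_j/S_{j-1}}wP\Big).
\]
Dually, $e_{-1}$ is the sum over cosets for the last $d-j$ variables.

We identify $\bigoplus_jR_j$ with the representation $(\Ql[\tau_1,\dots,\tau_d]\otimes(\Ql^2)^{\otimes d})^{S_d}$ of $GL_2$. Its elements are equivariant families of polynomials $P_I$, indexed by the subsets $I\subset\{1,\dots,d\}$, and the component in $R_j$ is $P_{\{1,\dots,j\}}$. Our formulas become
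\[
(e_{+1}P)_I=\sum_{i\in I}P_{I\setminus\{i\}},\qquad(e_{-1}P)_I=\sum_{i\notin I}P_{I\cup\{i\}} .
\]
These are the actions of the two elements of the Lie algebra. So the kernel of the surjection $\bigoplus_j\kappa_j$ is a subrepresentation.

The map $\sigma$ reverses flags, and it replaces each graded piece by the inverse of its Frobenius pullback. Hence $\sigma^*\tau_i=-q\tau_{d+1-i}$. Since $J$ acts by passing from $I$ to its complement, the last assertion follows. \qed

%---------------------------------------------------------------
\section{Intersection calculus of special cycles}

The aim of this section is the following formula.

\begin{The}\label{trace}
\[
\Int^\eps(L)=\Tr\big(e_{\eps_r}\cdots e_{\eps_1}\sigma^*\mid H^*(M,\Zl)\big).
\]
\end{The}

We first embed $M$ into a sheaf with a diagonal class, by letting $T$ vary. For a pair $x=(\alpha,\beta)\in P_n(E)$ put $T(x)=\beta\alpha$. Let $\tilde\cM$ be the sheaf of modules $E$ with a pair $x$ such that $\alpha$ is an isogeny and $T(x)\equiv T\bmod\bI$. These objects have no automorphisms. They are framed by the requirement $\bar x=\mathbf x$. The additive group $\mathcal A=M_n(\bI)$ acts by
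\[
a*(\alpha,\beta)=\big(\alpha,(1+T(x)a)^{-1}\beta\big)=\big(\alpha,\beta(1+\alpha a\beta)^{-1}\big).
\]
After inverting $\det\beta$ this reads $\beta^{-1}\mapsto\beta^{-1}+\alpha a$, so it is a free action. Let $\cM=\tilde\cM/\mathcal A$.

Put $\sigma a=\varphi(a)^t$ and write $\sigma x=(\alpha_1,\beta_1)$. A direct calculation gives, for any matrix $T'$,
\begin{gather}
\sigma(a*x)=\eta\cdot(\sigma a*\sigma x),\qquad\text{where }\eta=(1+\alpha_1\,\sigma a\,\beta_1)^{-1},\label{eta}\\
T(a*x)-T'=(1+T(x)a)^{-1}\big(T(x)-T'-T(x)\,a\,T'\big).\label{gram}
\end{gather}
By (\ref{eta}), $\sigma$ acts on $\cM$. By (\ref{gram}), the function
\[
\nu(x)=\inf_a\|T(a*x)-T\|
\]
on $\cM$ is the distance of $T(x)-T$ from the image of the isogeny $a\mapsto T(x)aT$. So Lemma \ref{isog} applies to it. Its zero locus is $M$, and
\begin{equation}\label{contr}
\nu(\sigma x)=\nu(x)^q .
\end{equation}

Two objects $x$, $x'$ define the same point of $\cM$ if and only if $\alpha$ and $\alpha'$ have the same degree, $\alpha\in\Hom(E',E)\alpha'$, and $T(x)-T(x')\in T(x)M_n(\bA)T(x')$. Hence the diagonal of $\cM$ is closed. On a convex cover of a neighborhood it is given by
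\begin{equation}\label{diaM}
h\,(a*x')=x,\qquad h=1+v\in1+\bI\End(E),\quad a\in\mathcal A .
\end{equation}
The linear part is $(v,a)\mapsto(v\alpha',-\beta'v-T(x')a\beta')$. If $\alpha'$ has degree $j$, this is an isogeny of degree $nj+n(2d-j)=2nd$. The proof of Proposition \ref{diagonal} now applies and shows that the class $\Delta_\cM$ of (\ref{diaM}) is a diagonal class.

Next let $\cH$ be the sheaf of chains $(E_i,g_i)$ of type $\eps$, without the condition $E_r=\sigma E_0$, together with an object $(E_r,x)$ of $\tilde\cM$, modulo $\mathcal A$. It is a tower of $r$ sheaves $\cP(E_i)$ or $\cP(E_i^\vee)$ over $\cM$. Let $\pr_r:\cH\to\cM$ be the projection. In the same way as before, the triangular system
\begin{equation}\label{diaH}
h_r(a*x')=x,\qquad(h_0,\dots,h_r)\cdot g'=g
\end{equation}
defines a diagonal class $\Delta_\cH$ of dimension $2nd+rn$.

Let $\cC\subset\cH$ be the solution locus of the linear system
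\[
\partial_g(y_0,\dots,y_{r-1},x)=0 ,
\]
and let $u\in H^{2rn}_\cC(\cH)$ be its class. The locus is stable under $\mathcal A$, so the class descends by Lemma \ref{convex}. By Lemma \ref{rules} (iii), $u$ is the product of $r$ classes of the kind used to define the transfer, and $\cC$ is their closed zero locus. The solution $y_0$ defines a map $\pr_0:\cC\to\cM$ with $\nu\circ\pr_0=\nu\circ\pr_r$. The preimage $\cC_M\subset\cC$ of $M$ is the scheme of chains in $M^{r+1}$, and it contains $Z(L)$. We put
\[
\zeta=u\cdot(\pr_r,\sigma\circ\pr_0)^*\Delta_\cM .
\]

\begin{Pro}\label{exchange}
The locus $\pr_r=\sigma\circ\pr_0$ in $\cC$ is $Z(L)$, and $\deg\zeta=\Int^\eps(L)$.
\end{Pro}
\emph{Proof.} Write $Z=Z(L)$. We compare the two classes on $\cN\times\cH$. Consider the open subsheaf where the two chains have the same framed reduction and the first lies in the open set $U$ of section 2. Pass to the convex cover on which a representative $(g',x')$ of the second point is chosen, together with isomorphisms $E'_i\cong E_i$ for $0\le i\le r$ which lift the identity. On this cover consider the system
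\begin{equation}\label{I}
\partial_g(w_0,\dots,w_{r-1},\sigma w_0)=0,\qquad h_r(a*x')=\sigma w_0,\qquad h\cdot g'=g
\end{equation}
in the unknowns $w_0,\dots,w_{r-1}$, $h=(h_0,\dots,h_r)$ and $a$. It consists of (\ref{cyc}) followed by (\ref{diaH}). By Lemma \ref{rules} (iii) its class is
\[
[Z(L)]\cdot\Delta_\cH|_{Z\times\cH}.
\]

We transform (\ref{I}) by Lemma \ref{rules}. Substituting the second and third equations into the first, we replace the first by
\[
\partial_{h\cdot g'}\big(w_0,\dots,w_{r-1},h_r(a*x')\big)=0 .
\]
Let $\lambda_a$ be the linear automorphism $(\alpha,\beta)\mapsto(\alpha,(1+T(x')a)^{-1}\beta)$, and introduce new unknowns by $w_i=h_i\lambda_a(y_i)$. Up to an invertible linear map, the first equation becomes
\begin{equation}\label{IIa}
\partial_{g'}(y_0,\dots,y_{r-1},x')=0 .
\end{equation}
This involves only the $y_i$, and its class is $u$.

We restrict to the locus where (\ref{IIa}) is solved. There $T(y_i)=T(x')$, so that $\lambda_a(y_i)=a*y_i$. By (\ref{eta}) the second equation reads
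\[
h_r(a*x')=\sigma h_0\cdot\eta\cdot(\sigma a*\sigma y_0),
\]
where $\eta$ depends on $a$ through $\sigma a$. We replace $h_r$ and $a$ by the unknowns
\[
h'=\eta^{-1}(\sigma h_0)^{-1}h_r,\qquad a'=a-\sigma a .
\]
The linear part of this substitution is the identity. We apply $\eta^{-1}(\sigma h_0)^{-1}$ and then $(-\sigma a)*$ to both sides of the second equation. It becomes
\begin{equation}\label{IIb}
h'(a'*x')=\sigma y_0 .
\end{equation}
This involves only $h'$ and $a'$, and its class is $(\pr_r,\sigma\circ\pr_0)^*\Delta_\cM$.

On the locus where (\ref{IIb}) is solved as well, $h'$, $a$ and $\eta$ are known. The third equation is
\begin{equation}\label{IIc}
(h_0,\dots,h_{r-1},\sigma h_0)\cdot g''=g,\qquad\text{where }g''=(1,\dots,1,\eta h')\cdot g' .
\end{equation}
The pairs $a*y_0,\dots,a*y_{r-1},\eta h'(a*x')$ are compatible with $g''$. The last of them equals $\sigma(a*y_0)$, by (\ref{IIb}) and (\ref{eta}). So $g''$ is a point of $Z\subset\cN$, and its image in $\cH$ is $(g',x')$.

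Every point of $\cC$ with $\pr_r=\sigma\circ\pr_0$ lifts locally to our cover. Indeed, it suffices to choose an isomorphism $E'_r\cong\sigma E'_0$ compatible with the framings and to take $g=g'$. This proves the first assertion. It also shows that (\ref{IIc}) is the system (\ref{dia}) over $Z\times\cN$. Altogether,
\[
[Z(L)]\cdot\Delta_\cH|_{Z\times\cH}=\zeta\cdot\Delta_\cN|_{Z\times\cN}
\]
in the cohomology of $\cN\times\cH$ with supports in the diagonally embedded $Z$. Multiplication by $\Delta_\cH$ sends a point class of $\cN$ to a point class of $\cN\times\cH$, so it preserves degrees. The same holds for multiplication by $\Delta_\cN$. \qed

\medskip
To calculate $\deg\zeta$ we need to know that $M$ and its closed tubes support the same cohomology. Let $C$ be a completed algebraic closure of $k(\!(t)\!)$.

\begin{Lem}\label{tube}
Let $\cX$ be a sheaf with a map to $\cM$, and let $Y$ be a sheaf over $\Spa C$. Then
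\[
R\Gamma_{\{\nu=0\}}(\cX\times Y)\to R\Gamma_{\{\nu\le|t|\}}(\cX\times Y)
\]
is an isomorphism.
\end{Lem}
\emph{Proof.} We compare the complements. By descent it suffices to consider a strictly totally disconnected $S\to\cX$ on which $\nu>0$, and to show that $S\times Y$ has the same cohomology as its open subspace $\{\nu>|t|\}$. Choose a pseudo-uniformizer $\varpi$ on $S$. For an interval $I=[a,b]$ with positive rational endpoints, let $(S\times Y)_I$ be the open subspace $|\varpi|^b\le|t|\le|\varpi|^a$.

{\bf Claim:} \emph{For $I\subset I'$, restriction from $(S\times Y)_{I'}$ to $(S\times Y)_I$ is an isomorphism on cohomology.}

The space $(S\times\Spa C)_I$ is qcqs over $\Spa C$. By (S1) we may therefore assume that $Y=\Spa C$. Every finite extension of $k(\!(t)\!)$ has the form $k(\!(t')\!)$. So $(S\times\Spa C)_I$ is an inverse limit of closed annuli over $S$, and its cohomology is the direct limit of theirs (\cite{S}, Proposition 14.9). The transition maps multiply the relative $H^1$ by the degrees of the extensions. Hence the limit is $R\Gamma(S,\Lambda)$ for every $I$. This proves the claim.

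The space $S\times Y$ is an increasing union of subspaces $(S\times Y)_I$. By Lemma \ref{isog} the function $\log\nu/\log|\varpi|$ is continuous on the profinite set $\pi_0(S)$. So $\{\nu>|t|\}$ is an increasing union of subspaces $\coprod_i(S_i\times Y)_{I_i}$, where $S=\coprod_iS_i$ is a finite partition into open and closed subsets. The lemma follows from the claim. \qed

\medskip\noindent
\emph{Proof of Theorem \ref{trace}.} We work with coefficients $\Lambda$. By (S2) we may pass to $C$, which we indicate by an index. By Proposition \ref{cohom}, $H_*(M)$ has a basis $\gamma_i$ of elements of even degree.

Let $Y=\{\nu<|t|\}\subset\cM_C$. The restriction of $\Delta_\cM$ to $\cM\times Y$ is supported in the locus where the first component satisfies $\nu\le|t|$. By Lemma \ref{tube} and Proposition \ref{duality} we can write, in the cohomology with these supports,
\begin{equation}\label{kunneth}
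\Delta_\cM|_{\cM\times Y}=\sum_i\cl(\gamma_i)\times b_i,\qquad b_i\in H^*(Y).
\end{equation}
Restrict this identity to $\cM\times M_C$ and apply Lemma \ref{tube} again. The definition of $\cl$ then shows that the $b_i|_M$ form the basis dual to the $\gamma_i$.

The open subsheaf $\cH'=\{\nu^q<|t|\}$ of $\cH_C$ contains $\{\nu\le|t|\}$. By (\ref{contr}), the map $(\pr_r,\sigma\circ\pr_0)$ sends $\cC_C\cap\cH'$ to $\cM\times Y$. We pull back (\ref{kunneth}) and multiply by $u$. This gives
\begin{equation}\label{zeta}
\zeta=\sum_i\pr_r^*\cl(\gamma_i)\cdot\big(u|_{\pr_r^{-1}M}\cdot\pr_0^*\sigma^*(b_i|_M)\big)
\end{equation}
with supports in $\cC_C\cap\{\nu\le|t|\}$. Here we have used that $\cl(\gamma_i)$ is supported on $M$, so that only the restriction of $b_i$ to $M$ enters. Both sides come from classes with supports in $\cC_M$. By Lemma \ref{tube} for $\cH$ and for $\cH\setminus\cC$, the identity (\ref{zeta}) already holds in $H^*_{\cC_M}(\cH)$.

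Now we integrate along the $r$ steps of the tower $\cH\to\cM$. Apply Lemma \ref{rules} (iii) to (\ref{diaH}), solving for $(h_r,a),h_{r-1},\dots,h_0$ in this order. It shows that a point class of $\cH$ is the product of a point class of $\cM$ and of $r$ classes as in Lemma \ref{point}. So the integration preserves degrees. By the projection formula and the definition of the Hecke operators, it sends the right hand side of (\ref{zeta}) to
\[
\sum_i\cl(\gamma_i)\cdot e_{\eps_r}\cdots e_{\eps_1}\sigma^*(b_i|_M).
\]
The degree of this class is $\sum_i\langle\gamma_i,e_{\eps_r}\cdots e_{\eps_1}\sigma^*(b_i|_M)\rangle$, which is the trace. We conclude by Proposition \ref{exchange} and pass to the limit over $\Lambda$. \qed

%---------------------------------------------------------------
\section{Representation densities}

The lattice $L$ has an orthogonal basis with norms $\pi^{a_1},\dots,\pi^{a_n}$, where $a_1\le\dots\le a_n$. Let $L^\flat$ be the lattice with exponents $(a_1,\dots,a_{n-1})$, and let $L^+$ be the one with exponents $(a_1,\dots,a_{n-1},a_n+2)$. We use three known facts from \cite{LZ1}, \S3, where $p$ is arbitrary. For $n=1$ one has $\Den(X,L)=\sum_{j=0}^d(-X)^j$. In general there is the functional equation
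\begin{equation}\label{fe}
\Den(X,L)=(-X)^d\Den(1/X,L).
\end{equation}
Finally there is Terstiege's hermitian version of Katsurada's recursion (\cite{T3}, Theorem 5.1; \cite{LZ1}, Proposition 3.7.1),
\begin{equation}\label{ter}
\Den(X,L^+)=X^2\Den(X,L)+(1-X)\Den(-qX,L^\flat).
\end{equation}

\begin{Pro}\label{ennola}
We have $\Den(X,L)=S_{a_1,\dots,a_n}(-X,-q)$, that is,
\[
c_j=(-1)^j\sum_i(-q)^i\dim H^{2i}(M_j,\Ql).
\]
\end{Pro}
\emph{Proof.} Put $D(X,L)=S_{a_1,\dots,a_n}(-X,-q)$. Since $M_j\cong M_{d-j}$, this polynomial satisfies (\ref{fe}). Applying (\ref{rec}) twice, we see that it satisfies (\ref{ter}). We show by induction on $n$ that the difference $G=\Den-D$ vanishes. For $n=1$ every $M_j$ is a point, and the assertion is clear. For $n>1$, the induction hypothesis and (\ref{ter}) give $G(X,L^+)=X^2G(X,L)$. By (\ref{fe}) it follows that
\[
G(X,L^+)=(-X)^{d+2}X^{-2}G(1/X,L)=G(X,L).
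\]
Hence $(1-X^2)G(X,L)=0$. \qed

\medskip\noindent
\emph{Proof of Theorem \ref{C}.} If $L$ is not integral, both sides vanish. Otherwise, by Theorem \ref{trace} and Proposition \ref{gl2},
\[
\sum_\eps\Int^\eps(L)=\sum_i(-q)^i\Tr\big((e_{+1}+e_{-1})^rJ\mid H^{2i}(M,\Ql)\big).
\]
The operator $e_{+1}+e_{-1}$ is the action of the matrix $J$, regarded as an element of the Lie algebra. This matrix is conjugate to $\diag(1,-1)$. On $H^{2i}(M_j,\Ql)$, the matrix $\diag(1,-1)$ acts by $d-2j$ as an element of the Lie algebra, and by $(-1)^j$ as an element of the group. By Proposition \ref{ennola} we obtain
\[
\sum_\eps\Int^\eps(L)=\sum_j(d-2j)^rc_j .
\]
Since $q^{ds}\Den(q^{-2s},L)=\sum_jc_jq^{(d-2j)s}$, this is the assertion. \qed

\medskip\noindent
\emph{Proof of Theorem \ref{B}.} For $0\le j\le d/2$ and $m=d-2j$, the representation $\mathrm{Sym}^m\otimes\det^j$ occurs in $H^{2i}(M,\Ql)$ with multiplicity $\dim H^{2i}(M_j,\Ql)-\dim H^{2i}(M_{j-1},\Ql)$. Since $\det J=-1$, Theorem \ref{trace} and Propositions \ref{gl2} and \ref{ennola} give
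\[
\Int^\eps(L)=\sum_{0\le j\le d/2}(c_j+c_{j-1})\Tr\big(e_{\eps_r}\cdots e_{\eps_1}J\mid\mathrm{Sym}^{d-2j}\big).
\]
The space $\mathrm{Sym}^m$ has a basis $v_0,\dots,v_m$ with
\[
e_{+1}v_{i-1}=i\,v_i,\qquad e_{-1}v_{i+1}=(m-i)\,v_i,\qquad Jv_i=v_{m-i}.
\]
If $m\not\equiv r\bmod2$, the operator has no nonzero diagonal entry. Otherwise it has at most one, which belongs to the path
\[
i_s=\tfrac12\Big(m+\sum_{t\le s}\eps_t-\sum_{t>s}\eps_t\Big),\qquad0\le s\le r .
\]
The $s$-th step contributes the factor $i_s$ if $\eps_s=1$, and the factor $m-i_s$ if $\eps_s=-1$. In both cases this equals
\[
\tfrac12\Big(m+1+\eps_s\Big(\sum_{t<s}\eps_t-\sum_{t>s}\eps_t\Big)\Big).
\]
If the path does not stay in $[0,m]$, the trace is zero. Since $i_0+i_r=m$, the path then contains a step from $-1$ to $0$ or from $m+1$ to $m$, so the product of the factors is zero as well. \qed

\end{document}
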